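\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\D{\mathbb{D}}
\def\O{\mathcal{O}}
\def\V{\mathcal{V}}
\def\H{\mathcal{H}}
\def\Fil{\mathcal{F}}
\def\Cone{\mathcal{C}}
\def\p{\mathfrak{p}}
\def\P{\mathfrak{P}}
\def\Zip{\mathfrak{Z}}
\def\Fr{\mathrm{Fr}}
\def\Ver{\mathrm{Ver}}
\def\Ig{\mathrm{Ig}}
\def\ov{\overline}
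\def\wh{\widehat}

\begin{document}

\title[The cone conjecture for splitting models]{The cone conjecture for splitting models of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to multiples, the weights of non-zero mod $p$ automorphic forms on Pappas-Rapoport splitting models. We treat Hilbert-Siegel varieties, and unitary Shimura varieties of any signature whose CM extension splits above $p$. The odd prime $p$ may ramify arbitrarily in the totally real field. The weights which occur are exactly those which occur on a stack of zips. This proves the cone conjecture of Goldring-Koskivirta for these varieties at ramified primes, in every rank.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the existence of mod $p$ automorphic forms of a given weight when $p$ is \emph{ramified}. We work on the special fibers of the splitting models of \cite{PR}, and we show that the saturated cone of weights can be computed on a finite dimensional quotient stack. In particular, we extend the description of this cone given by Diamond-Kassaei \cite{DK23} in the ramified Hilbert case to vector valued forms on symplectic and unitary groups of any rank.\\

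In characteristic $p$ there are automorphic forms in weights where none exist in characteristic zero, the first examples being the partial Hasse invariants. At a prime of good reduction, the special fiber $X$ of a Hodge type Shimura variety maps to a stack $\Zip$ of $G$-zips (\cite{PWZ11, PWZ15}), and the automorphic vector bundles $\V(\lambda)$ come from $\Zip$. For $S=X$ or $S=\Zip$, set
\[\Cone(S)=\{\lambda\mid H^0(S,\V(N\lambda))\neq 0\ \text{for some}\ N\geq 1\}.\]
The \emph{cone conjecture} of Goldring-Koskivirta \cite{GK18} predicts that $\Cone(X)=\Cone(\Zip)$. They proved it for Hilbert modular varieties (see also \cite{DK17}), for Siegel varieties of genus two and, when $p\geq 5$, of genus three, and for several unitary groups in at most four variables, cf. \cite{GK18, GK22}. For Siegel varieties of any genus, Koskivirta \cite{Ko23} bounded $\Cone(X)$ from above by restricting to Hilbert modular subvarieties. The sections of $\V(\lambda)$ on $\Zip$ were described by Imai-Koskivirta in \cite{IK}.

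If $p$ ramifies in the totally real field, the canonical integral model is singular and most automorphic bundles do not extend to it. They do extend to the splitting model, which is smooth in the cases considered here. Its special fiber carries a zip structure, constructed by Reduzzi-Xiao \cite{RX} in the Hilbert case and by Shen-Zheng \cite{SZ} for PEL data. Some of the maps in this structure are \emph{linear} instead of Frobenius linear, and this changes the shape of the cone. The conjecture makes sense word for word in this setting. As far as we know, it has been proved at ramified primes only for Hilbert modular varieties, in \cite{DK23}.\\

Let $p$ be an odd prime and $F\neq\Q$ a totally real field. We consider two kinds of PEL data:
\begin{itemize}
\item[(A)] a skew-hermitian space of any signature and any dimension $n\geq 2$, for a CM extension $E|F$ in which all primes above $p$ split;
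\item[(C)] a symplectic space over $E=F$ of any dimension $n=2g$.
\end{itemize}
No condition is imposed on the decomposition of $p$ in $F$. Let $X$ be the geometric special fiber of the splitting model with maximal level at $p$, and let $\Zip$ be the stack defined in subsection \ref{subsec zips}.

\begin{theorem}[Theorem \ref{thm main}]\label{thm intro}
In cases {\rm (A)} and {\rm (C)} we have $\Cone(X)=\Cone(\Zip)$.
\end{theorem}

We also describe this cone in representation theoretic terms. Here is the simplest instance. In case (C) with $p$ totally ramified of degree $e$, the Hodge bundle has a filtration with graded pieces $C_1,\dots,C_e$ of rank $g$.

\begin{corollary}[cf. Corollary \ref{cor HS}]
In this situation, some positive power of $\bigotimes_l(\det C_l)^{k_l}$ has a non-zero section on $X$ if and only if
\[p(k_1+\cdots+k_{m-1})+k_m+\cdots+k_e\geq 0\quad\text{for all}\quad 1\leq m\leq e.\]
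\end{corollary}

Thus the cone depends on the ordering of the embeddings used to define the model. It also contains weights such as $(1,-1,0,\dots,0)$, which do not depend on $p$.\\

Let us explain the proof, beginning with case (C). On an Igusa cover of the ordinary locus, a form $s$ of weight $\lambda$ becomes a function with values in a fixed representation $V(\lambda)$. We restrict $s$ to Hilbert modular subvarieties, on which $\V(\lambda)$ is a sum of line bundles, and find that certain coordinates of $s$ vanish there. In characteristic zero this kind of argument goes back to Freitag \cite{Fr}. The important point for us is that the vanishing coordinates are the \emph{same} on all prime to $p$ Hecke translates of these subvarieties, and that the translates are Zariski dense. So all values of $s$ lie in one subspace of $V(\lambda)$. The vectors in that subspace, viewed as constant sections, have no poles along the non-ordinary locus. Taking a norm as in \cite{Ko19} then gives a section on $\Zip$.

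In case (A) the ordinary locus may be empty, and the values of $s$ need not give regular constant sections. We define a grading on $V(\lambda)$ which records the Frobenius twists in the zip, and prove that the values of the \emph{top degree component} of $s$ do (Proposition \ref{prop top}). We do not treat unitary groups when a prime above $p$ is inert or ramified in $E|F$.\\

Here is the plan of the paper. In section 2 we recall splitting models and describe $\Zip$ in codimension one. In section 3 we study the case $n=2$. In section 4 we prove that certain CM points are dense in the Igusa cover. In section 5 we prove the main theorem and make it explicit in the Hilbert-Siegel case.

\section{Splitting models and zips}

In this section we fix the notation and collect the facts about splitting models which we need.

\subsection{The moduli problem}\label{subsec moduli}
Let $k=\ov{\F}_p$ and fix an isomorphism $\mathbb{C}\simeq\ov{\Q}_p$. Let $W$ be the $E$-space in (A) or (C), and $G$ its isometry group over $\Q$. Fix a self-dual $\O_E\otimes\Z_p$-lattice in $W\otimes\Q_p$ and a sufficiently small level $K^p\subset G(\mathbb{A}_f^p)$.

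For each prime $\p|p$ of $F$, choose $\P|\p$ in $E$, so that $E_\P=F_\p$. We write $\O_\p,\varpi,e,f$ and $q=p^f$ for the ring of integers, a uniformizer, the ramification index, the residue degree and the order of the residue field $\F_\p$. The set $\Theta_\p$ of embeddings $F_\p\to\ov{\Q}_p$ is labelled by pairs $\theta=(j,l)$, where $j\in\Z/f\Z$ gives the embedding of $\F_\p$ and $1\leq l\leq e$. It is cyclically ordered: we put
\[\theta+1=(j,l+1),\ p_\theta=1\quad\text{if}\ l<e,\qquad\qquad \theta+1=(j+1,1),\ p_\theta=p\quad\text{if}\ l=e.\]
Let $\Theta=\coprod_\p\Theta_\p$. In case (A) the signature of $W$ at $\theta$ is denoted by $(a_\theta,n-a_\theta)$. In case (C) we set $a_\theta=g$. We call $\theta$ a \emph{leg} if $0<a_\theta<n$.

The $k$-scheme $X$ classifies abelian schemes $A$ up to prime to $p$ isogeny, with an $\O_E$-action, a prime to $p$ polarization, a $K^p$-level structure and a splitting structure. To describe the last one, write the $\P$-part of $\omega_A\subset H^1_{\rm dR}(A)$ as $\bigoplus_j\omega_j\subset\bigoplus_j\H_j$. A splitting structure consists of filtrations by subbundles
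\[0=\Fil_j^0\subset\cdots\subset\Fil_j^e=\omega_j,\qquad \varpi\Fil_j^l\subset\Fil_j^{l-1},\qquad \mathrm{rank}\,\Fil_j^l/\Fil_j^{l-1}=a_{(j,l)},\]
with $(\Fil_j^l)^\perp=\varpi^{l-e}\Fil_j^l$ in case (C). We use actual polarizations and the isometry group. The geometric components so obtained are those of the usual moduli spaces for the similitude group. We use the following results.
\begin{enumerate}
\item[(F1)] The integral splitting model is smooth. By Serre-Tate and Grothendieck-Messing theory, first order deformations of a point correspond to liftings of the filtrations $\Fil_j^\bullet$. Moreover
\[M_{(j,l)}=\varpi^{-1}\Fil_j^{l-1}/\Fil_j^{l-1}\quad\supset\quad C_{(j,l)}=\Fil_j^l/\Fil_j^{l-1}\]
is a vector bundle of rank $n$ with a subbundle. In case (C) they are symplectic and Lagrangian respectively. See \cite{PR, BH} and \cite[section 2]{SZ}.
\item[(F2)] By the compactifications of Lan \cite{Lan}, specialization is a bijection between the geometric connected components of the generic and special fibers. The integral model is proper if $W$ is anisotropic. If $n=2$, then $X$ is either projective, or of dimension $[F:\Q]\geq 2$ and the complement of a finite set in a projective scheme.
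\end{enumerate}

Let $L=\prod_\theta(\GL_{a_\theta}\times\GL_{n-a_\theta})$ in case (A) and $L=\prod_\theta\GL_g$ in case (C), with diagonal torus $T$. The frames of the bundles $C_\theta$ and $M_\theta/C_\theta$ (taken dual to each other in case (C)) form an $L$-torsor. For $\lambda\in X^*(T)$, let $V(\lambda)$ be the space of sections of the corresponding line bundle on the flag variety of $L$, and $\V(\lambda)$ the associated vector bundle. The ring $\bigoplus_{N\geq 0}V(N\lambda)$ is a domain.

\subsection{Zips and lattice chains}\label{subsec zips}
A \emph{zip} over a $k$-scheme consists of rank $n$ bundles $M_\theta$ for $\theta\in\Theta$, subbundles $C_\theta,D_\theta\subset M_\theta$ with $C_\theta$ of rank $a_\theta$, and isomorphisms
\begin{equation}\label{eq zip}
C_\theta^{(p_\theta)}\simeq M_{\theta+1}/D_{\theta+1},\qquad (M_\theta/C_\theta)^{(p_\theta)}\simeq D_{\theta+1}.
\end{equation}
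Here $(p)$ is the Frobenius pullback and $(1)$ is the identity. In case (C) we require $M_\theta$ to be symplectic, $C_\theta$ and $D_\theta$ to be Lagrangian, and the two isomorphisms to be compatible with the pairings. Let $\Zip$ be the stack of zips.

The bundles in (F1) underlie a zip, cf. \cite{RX} and \cite[subsection 3.2]{SZ}. For $l<e$, the isomorphisms \eqref{eq zip} come from $\varpi:M_{\theta+1}\to M_\theta$ and the natural map $M_\theta\to M_{\theta+1}$. For $l=e$, they come from $\Ver\circ\varpi^{1-e}$ and $\Fr$, where $\Ver$ and $\Fr$ are the Verschiebung and the Frobenius. (We normalize these maps and the pairings by constants in $k^\times$, and we keep the linear maps linear.) We get a morphism $\zeta:X\to\Zip$ along which the $\V(\lambda)$ are pulled back.

Over a perfect ring, let $\bigoplus_j\D_j$ be the Dieudonn\'e module of $A[\P^\infty]$. A splitting structure is the same as a system of lattices
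\[p\D_j=\Lambda_j^0\subset\Lambda_j^1\subset\cdots\subset\Lambda_j^e=\Ver\,\D_{j+1},\qquad \Fr\,\Lambda_j^e=\Lambda_{j+1}^0,\]
where $\Lambda_j^l/\Lambda_j^{l-1}$ is killed by $\varpi$ and locally free of rank $a_{(j,l)}$. In case (C), each lattice is self-dual up to the appropriate power of $\varpi$. Using $\Fr$, we regard these lattices as one doubly infinite chain $(\Lambda_\theta)$ on which $\Fr^f$ acts by a shift. Up to Frobenius twists,
\begin{equation}\label{eq chain}
M_\theta=\varpi^{-1}\Lambda_{\theta-1}/\Lambda_{\theta-1},\qquad C_\theta=\Lambda_\theta/\Lambda_{\theta-1},\qquad D_\theta=\varpi^{-1}\Lambda_{\theta-2}/\Lambda_{\theta-1}.
\end{equation}
Over perfect rings $p$-divisible groups are equivalent to Dieudonn\'e modules (Gabber, Lau \cite{Lau}). Therefore:
\begin{enumerate}
\item[(F3)] Given a point of $X$ over a perfect scheme, any other system of lattices of the same kind in its isocrystal defines another point of $X$, which is $p$-isogenous to the first. In case (A), one modifies the $p$-divisible group at the conjugate of $\P$ by duality.
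\end{enumerate}

\subsection{The stack of zips in codimension one}
Define the \emph{standard zip} $\mathbf{z}_0$ over $k$ by $M_\theta=\bigoplus_{i=1}^nke_i$ and
\[C_\theta=\langle e_i\mid i\leq a_\theta\rangle,\qquad D_{\theta+1}=\langle e_i\mid i>a_\theta\rangle,\]
with the maps \eqref{eq zip} sending $e_i$ to $e_i$. In case (C), $e_i$ is paired with $e_{n+1-i}$. For a leg $\theta$ and $i=a_\theta$, let $\mathbf{z}_\theta$ be obtained from $\mathbf{z}_0$ by replacing $(e_i,e_{i+1})$ with $(e_{i+1},-e_i)$ in the definitions of $C_\theta$ and of the two maps issuing from $M_\theta$.

A \emph{break} of $\p$ is an integer of the form $a_\theta$ with $\theta\in\Theta_\p$ a leg. In case (A), let $\Gamma_\p\subset\GL_n(\F_\p)$ be the block diagonal subgroup defined by the breaks of $\p$. In case (C), let $\Gamma_\p=\GL_g(\F_\p)$. Put $\Gamma=\prod_\p\Gamma_\p$.

\begin{lemma}\label{lem stack}
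The stack $\Zip$ is smooth and irreducible, and has finitely many points. The group scheme $\Aut(\mathbf{z}_0)$ is finite with $k$-points $\Gamma$, and $\mathbf{z}_0$ defines a dense open substack $\Zip^\circ$. The points of codimension one are the $\mathbf{z}_\theta$.
\end{lemma}
\begin{proof}
Let $\mathsf{G}=\GL_n^\Theta$ or $\Sp_n^\Theta$, and let $P,Q\subset\mathsf{G}$ be the stabilizers of the standard $(C_\theta)$ and $(D_\theta)$. The rule $\varphi(x)_{\theta+1}=x_\theta^{(p_\theta)}$ defines an isogeny between their Levi subgroups. Trivializing $M_\theta$ in two ways, adapted to $C_\theta$ and to $D_\theta$, gives $\Zip=[\mathsf{E}\backslash\mathsf{G}]$, where $\mathsf{E}\subset P\times Q$ is the zip group of $(\mathsf{G},P,Q,\varphi)$, cf. \cite{PWZ15}. We have $\dim\mathsf{E}=\dim\mathsf{G}$.

The differential of any inner twist of $\varphi$ is nilpotent, so the datum is orbitally finite in the sense of \cite[section 7]{PWZ11}. By \cite[Theorems 5.11 and 7.5]{PWZ11}, the orbits are then indexed by the minimal length coset representatives $w$ for the Weyl group of $P$, with dimension $\dim P+\ell(w)$. Let $w_0$ and $w_L$ be the longest elements for $\mathsf{G}$ and $L$. For the frame given by the lower triangular Borel subgroup, the orbit of index $w$ contains $w_Lw_0w$. The longest index is $w_0w_L$, and those of length one less are the $w_0w_Ls_\alpha$ with $\alpha$ a simple root outside $L$. Thus the open orbit contains $1$, and the orbits of codimension one contain the $s_\alpha$. These are $\mathbf{z}_0$ and the $\mathbf{z}_\theta$.

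Finally, let $(x_\theta)_{\theta\in\Theta_\p}$ be a matrix entry of an automorphism of $\mathbf{z}_0$ over $k$, in a position $(i,i')$. We have $x_{\theta+1}=x_\theta^{p_\theta}$ unless $a_\theta$ separates $i$ and $i'$. When it separates them, $x_\theta=0$ or $x_{\theta+1}=0$, according to the order of $i$ and $i'$. So the entry is zero if some break separates $i$ and $i'$, and otherwise it is given by an arbitrary element of $\F_\p$.
\end{proof}

Set $X^\circ=\zeta^{-1}(\Zip^\circ)$. A \emph{frame} of a zip is an isomorphism with $\mathbf{z}_0$. Over the perfection of $X^\circ$, the frames form a finite \'etale $\Gamma$-torsor, which we denote by $\Ig$.

\subsection{CM points}\label{subsec CM}
In case (A), weak approximation gives an orthogonal basis of $W$, adapted to the lattice at $p$, whose $i$-th vector contributes to $a_\theta$ exactly when $i\leq a_\theta$. So every complex component contains a point which is prime to $p$ isogenous to a product $A_1\times\cdots\times A_n$ of polarized abelian varieties with CM by $\O_E$. The zip of the reduction of $A_i$ is the summand of $\mathbf{z}_0$ spanned by $e_i$.

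In case (C), fix an elliptic curve $E_0$ with CM by the integers of a field $K_0$ in which $p$ splits, and give $E_0\otimes\O_F$ an $\O_F$-linear prime to $p$ polarization. Every complex component contains a point which is prime to $p$ isogenous to $A_1\times\cdots\times A_g$, with all $A_i=E_0\otimes\O_F$. The zip of the reduction of $A_i$ is the summand of $\mathbf{z}_0$ spanned by $e_i,e_{n+1-i}$.

We say that $x\in X(k)$ is \emph{split} if it has a prime to $p$ quasi-isogeny to the reduction of one of these products, preserving the action, the polarization and the splitting structure. A point of $\Ig$ is \emph{split} if moreover the quasi-isogeny can be chosen so that the frame matches the factors $A_i$ with the summands above. By (F2), every component of $X$ contains a split point. In particular $X^\circ$ is dense in $X$.

\section{Splitting models of rank two}

In this section $n=2$, and $S$ is a connected component of $X$. We prove a vanishing result for functions on $S^\circ=S\cap X^\circ$, and a density result for Hecke orbits.

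\subsection{Partial Hasse invariants}
For a leg $\theta\in\Theta_\p$, let $\theta^-$ and $\theta^+$ be the previous and the next leg in $\Theta_\p$. If $\theta$ is the only leg, these are reached after a full turn. Put $q_\theta=p_{\theta^-}\cdots p_{\theta-1}$. The product of the $q_\theta$ over the legs in $\Theta_\p$ is $q$.

If $\eta$ is not a leg, then \eqref{eq zip} gives $M_\eta^{(p_\eta)}\simeq M_{\eta+1}$. We transport $D_{\theta^-+1}$ along these isomorphisms to a line $D'_\theta\subset M_\theta$. Then
\begin{equation}\label{eq Dprime}
D'_\theta\simeq(M_{\theta^-}/C_{\theta^-})^{\otimes q_\theta},\qquad M_\theta/D'_\theta\simeq C_{\theta^-}^{\otimes q_\theta}.
\end{equation}
The partial Hasse invariant $h_\theta$ is the map $C_\theta\to M_\theta/D'_\theta$. Let $Z_\theta\subset S$ be its zero locus. With $d$ legs in all, $\Zip$ has $2^d$ points by the proof of Lemma \ref{lem stack}, and every vanishing pattern of the $h_\theta$ occurs. So a geometric zip is determined by this pattern. In particular $S^\circ=S\setminus\bigcup Z_\theta$, and $\mathbf{z}_\theta$ is the zip for which only $h_\theta$ vanishes.

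By \eqref{eq chain}, the homothety classes of the $\Lambda_\theta$ form a path in the Bruhat-Tits tree, with one edge for each leg. The equation $h_\theta=0$ says that the edge $\theta$ retraces the edge $\theta^-$. At a geometric point of $S^\circ$ the path is thus a line, translated by $\Fr^f$, and its two ends split all the lattices. Hence if $\Theta_\p$ contains a leg, then
\begin{equation}\label{eq Y}
A[\P^\infty]\simeq Y_1\times Y_2
\end{equation}
at every geometric point of $S^\circ$, for two fixed isoclinic groups $Y_1,Y_2$ of $\O_\p$-height one and distinct slopes. Moreover the splitting structure at such a point is determined by $A$.

\begin{lemma}\label{lem Z}
\begin{enumerate}
\item The $Z_\theta$ are smooth divisors which meet transversally.
\item If $\theta^-\neq\theta$, then through each point of $Z_\theta(k)$ there passes a rational curve on which the degree of $\bigotimes C_\eta^{k_\eta}$ is a fixed positive multiple of $q_\theta k_\theta-k_{\theta^-}$.
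\item Each $Z_\theta$ is non-empty.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By (F1), a tangent vector is given by lifting $\Fil_j^1,\Fil_j^2,\dots$ in turn, with one free parameter for the line $C_\theta\subset M_\theta$ at each leg. The maps $\Fr$, $\Ver$ and all Frobenius pullbacks are constant to first order. So for $\theta=(j,l)$, the lifting of $D'_\theta$ depends only on the $\Fil_j^{l'}$ with $l'<l$. At a point of $Z_\theta$, the condition $C_\theta=D'_\theta$ therefore fixes the parameter at $\theta$ in terms of the earlier ones.

(2) At a point of $Z_\theta$, the lattices $\Lambda_{\theta^--1}$ and $\Lambda_\theta$ are homothetic. We replace $\Lambda_{\theta^-}$ by an arbitrary lattice strictly between $\Lambda_{\theta^--1}$ and $\varpi^{-1}\Lambda_{\theta^--1}$, and we change the homothetic lattices $\Lambda_{\theta^-+1},\dots,\Lambda_{\theta-1}$ and the Frobenius translates accordingly. By (F3) this maps the perfection of $\mathbb{P}^1$ to $S$. On it $C_{\theta^-}=\O(-1)$, $C_\theta=D'_\theta=\O(q_\theta)$, and the other $C_\eta$ are trivial.

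(3) Choose by weak approximation a maximal torus of $G$ which is compact at infinity and elliptic at every $\p$. It gives a CM point on each complex component. By (F2) we get a point of $S$ at which a quadratic field extension of $F_\p$ acts on $A[\P^\infty]$ up to isogeny. This is incompatible with \eqref{eq Y}, so $Z_\theta\neq\emptyset$ for some leg $\theta\in\Theta_\p$. If there are other legs, $Z_{\theta^+}$ has positive degree on the curve of (2), so it is non-empty too. We conclude by going around $\Theta_\p$.
\end{proof}

\subsection{Functions on the open stratum}
In case (C), the next result is a reformulation of the theorem of Diamond-Kassaei \cite{DK23}. The use of the rational curves is due to them; at unramified primes these curves were found by Tian-Xiao \cite{TX}.

\begin{proposition}\label{prop vanish}
Let $\theta$ be a leg, and let $S'$ be the perfection of a connected finite \'etale cover of $S^\circ$. Suppose that $\psi\in H^0(S',\O)$ has positive value at every valuation lying over a component of $Z_\theta$. Then $\psi=0$.
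\end{proposition}
\begin{proof}
After taking a $p$-power and a norm, we may assume that $\psi$ is a function on $S^\circ$. Suppose $\psi\neq 0$. For each leg $\eta$, let $m_\eta\in\Z$ be the largest pole order of $\psi$ along a component of $Z_\eta$. By hypothesis $m_\theta<0$. Then $\psi$ is a section of
\[\O\Big(\sum m_\eta Z_\eta\Big)=\bigotimes C_\eta^{k_\eta},\qquad k_\eta=q_{\eta^+}m_{\eta^+}-m_\eta,\]
which does not vanish identically on any $Z_\eta$. Let $\theta\in\Theta_\p$.

Assume first that $\Theta_\p$ has at least two legs. By Lemma \ref{lem Z} (2), $q_\eta k_\eta\geq k_{\eta^-}$ for all of them. Going around the cycle gives $qk_\eta\geq k_\eta$, so $k_\eta\geq 0$. This means $q_{\eta^+}m_{\eta^+}\geq m_\eta$, and going around again gives $m_\theta\geq 0$, a contradiction.

Assume now that $\theta$ is the only leg in $\Theta_\p$. Applying $p^{-f}\Fr^{2f}$ to all lattices at $\p$ defines, by (F3), an automorphism $\Phi$ of the perfection of $X$. It pulls $C_\theta$ back to $C_\theta^{q^2}$ and fixes the $C_\eta$ at the other primes. We consider $N>0$ divisible enough that $\Phi^N$ preserves $S$. By (F2), over an algebraically closed extension of $k$ there is a complete integral curve $B$ in $S$ through a geometric generic point and a point of $Z_\theta$. The section $\Phi^{N*}\psi$ is non-zero on $B$. Hence
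\[q^{2N}m_\theta(Z_\theta\cdot B)+\sum_{\eta\neq\theta}m_\eta(Z_\eta\cdot B)\geq 0.\]
Since $Z_\theta\cdot B>0$, this fails for large $N$.
\end{proof}

\subsection{Hecke orbits}
The \emph{Hecke orbit} of a point is its orbit under the correspondences from $G(\mathbb{A}_f^p)$. For any $n$, its Zariski closure $H$ is smooth of constant dimension along the orbit. Indeed, the correspondences are \'etale and preserve $H$, and the smooth locus of $H$ is open and dense. We will apply the local stabilizer principle of Chai \cite{Ch95}, together with the following results.
\begin{itemize}
\item Let $Y_1,Y_2$ be isoclinic $p$-divisible groups over $k$ with distinct slopes. The reduced locus in the equicharacteristic deformation space of $Y_1\times Y_2$ where the geometric isomorphism class is constant is a $p$-divisible formal group. Its isocrystal is the internal Hom of those of the $Y_i$, compatibly with the action of $\Aut(Y_1)\times\Aut(Y_2)$. See \cite[section 7]{Ch05}, \cite[section 4]{CS} and \cite[section 4]{DvH}.
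\item Let an open subgroup of a connected reductive $p$-adic group act on a $p$-divisible formal group over $k$, through a rational representation without trivial subquotient on the isocrystal. Then every stable, reduced and irreducible closed formal subscheme is a $p$-divisible subgroup, by \cite[Theorem 4.3]{Ch08}.
\item For an abelian variety $A$ over a field finitely generated over $\F_p$, one has $\End(A)\otimes\Z_p=\End(A[p^\infty])$, by \cite[Theorem 2.6]{dJ}.
\end{itemize}

\begin{proposition}\label{prop Hecke2}
The closure $H$ of the Hecke orbit of a split point $x\in S(k)$ contains $S$.
\end{proposition}
\begin{proof}
We may assume $\dim S>0$. Then $K=\End^0_E(A_x)$ is a commutative quadratic $E$-algebra, by \eqref{eq Y}. Let $I$ be the torus of isometries in $K$. The orbit of $x$ is $I(\Z_{(p)})\backslash G(\mathbb{A}_f^p)/K^p$, which is infinite. So the completion $\wh{H}$ at $x$ has positive dimension.

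By Serre-Tate theory $\wh{S}_x=\prod\wh{S}_\p$, over the primes $\p$ having a leg. The group $I(\Z_{(p)})$ acts on $\wh{S}_x$ through Hecke correspondences, so it preserves $\wh{H}$. By weak approximation and continuity, $\prod\O_\p^\times$ preserves $\wh{H}$. Here $u\in\O_\p^\times$ acts on $Y_1\times Y_2$ as $(u,1)$ in case (A), and as $(u,u^{-1})$ in case (C).

By \eqref{eq Y} and the sentence following it, $\wh{S}_\p$ is finite over the formal group attached to $Y_1\times Y_2$. By rigidity its image $\mathcal{G}_\p$ is a $p$-divisible subgroup. The two actions of $\O_\p$ on $\mathcal{G}_\p$, through $Y_1$ and through $Y_2$, agree, since the diagonal action extends over $\wh{S}_\p$. So $\mathcal{G}_\p$ has $\O_\p$-height one. By rigidity again, the image of $\wh{H}$ is a $p$-divisible subgroup of $\prod\mathcal{G}_\p$ stable under $\prod\O_\p^\times$. Hence it is a product of some of the $\mathcal{G}_\p$. If all of them occur, then $\dim\wh{H}=\dim S$ and we are done.

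Suppose that $\mathcal{G}_\p$ does not occur. Let $\kappa$ be the function field of the component of $H$ through $x$, and $\kappa'$ the fraction field of $\O(\wh{H})$. The slope filtration of $A[\P^\infty]$ splits over $\kappa'$ and over the perfection of $\kappa$. The splitting is unique and $\kappa'|\kappa$ is separable, so the splitting is defined over $\kappa$. For the same reason it descends to a finitely generated field of definition of $A_\kappa$. By de Jong's theorem, the subalgebra $\End^0_E(A_\kappa)\subset K$ is larger than $E$, so it equals $K$. An open subgroup of $\prod\O_\p^\times$ therefore acts trivially on the image of $\wh{H}$. This forces the image to be a point, contradicting $\dim\wh{H}>0$.
\end{proof}

\section{Density of split points}

In this section $n$ is arbitrary again. We embed splitting models of rank two in $X$, and use them to show that split points are dense.

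Let $x$ be a split point with its decomposition $\prod A_i$. In case (A), given $i<j$, we let the factor $A_i\times A_j$ vary in its splitting model, and keep the other factors fixed. At a sufficiently small level, this gives a morphism $S_{ij}\to X$ through $x$ from a connected component of a splitting model of rank two. In case (C) we get morphisms $S_i\to X$ in the same way, by varying $A_i$. They send Hecke orbits into Hecke orbits, and the pullback of the universal zip is the direct sum of the zips of the factors.

\begin{proposition}\label{prop dense}
The split points are Zariski dense in $\Ig$.
\end{proposition}
\begin{proof}
\emph{Step 1.} We show that the closure $H$ of the Hecke orbit of a split point $x$ contains the component of $X$ through $x$. As $H$ is smooth at $x$, it suffices to prove $T_xH=T_xX$. By Proposition \ref{prop Hecke2}, $H$ contains the images of all the morphisms above.

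In case (A), the linear space of liftings in (F1) decomposes into blocks indexed by pairs of factors, and the diagonal blocks are zero. So $T_xX=\bigoplus_{i<j}T_xS_{ij}$.

In case (C) the point $x$ is ordinary. Thus $T_xX$ is the space of symmetric bilinear forms on the free $\O_F\otimes k$-module $\omega_{A_x}$, and $T_xS_i$ consists of the multiples of the square of the $i$-th coordinate. The self-quasi-isogenies of the polarized variety $A_x$ form a unitary group $I$ in $g$ variables for $FK_0|F$. By weak approximation, $I(\Z_{(p)})$ is dense in $I(\Z_p)=\GL_g(\O_F\otimes\Z_p)$. This group preserves $T_xH$, and the translates of $T_xS_1$ span $T_xX$.

Hecke correspondences lift to $\Ig$ and preserve its split points. Since $\Ig$ is finite over the perfection of $X^\circ$, the closure of the orbit of a split point $y\in\Ig$ has dimension $\dim X$ at $y$. So the closure $\Sigma$ of the set of split points is a union of connected components of $\Ig$, and it maps onto $X^\circ$.

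\emph{Step 2.} It remains to see that $\Sigma$ is stable under $\Gamma$. In case (C) this holds because $I(\Z_{(p)})\to\Gamma$ is surjective. In case (A), the diagonal matrices preserve the split points. Let $y$ be a split point and $i<j$. Let $\Pi$ be the set of primes $\p$ with no break separating $i$ and $j$. It is enough to show that $\gamma y\in\Sigma$ for all $\gamma\in\prod_{\p\in\Pi}\SL_2(\F_\p)$, acting on $\langle e_i,e_j\rangle$. We may assume $\Pi\neq\emptyset$.

If $\Pi$ contains all $\p$, then $A_i$ and $A_j$ have the same CM type. By weak approximation, $\gamma$ is induced by a prime to $p$ self-quasi-isogeny of the polarized variety $A_i\times A_j$. So $\gamma y$ is split.

Otherwise $\dim S_{ij}>0$. The corresponding hermitian plane is definite at the embeddings in $\Theta_\p$ for $\p\in\Pi$, so the integral model $\mathcal{S}$ of $S_{ij}$ is smooth and proper. For such $\p$ all lattices of the chain are homothetic, and the filtrations lift uniquely along nilpotent thickenings. By Dieudonn\'e and Grothendieck-Messing theory, the $\P$-divisible group over $\mathcal{S}$ is then $A_i[\P^\infty]\otimes_{\O_\p}\mathbb{L}_\p$, with $\mathbb{L}_\p$ an \'etale $\O_\p$-local system of rank two. The frames at $\p$ of the rank two zip correspond to the bases of $\mathbb{L}_\p/\varpi$. On the complex fiber, these are the principal level $\P$ structures. The monodromy on them contains $\prod_{\p\in\Pi}\SL_2(\F_\p)$, by strong approximation for the special unitary group, which is not compact at infinity. As $\mathcal{S}$ is smooth and proper, the monodromy on the special fiber is the same. At the primes outside $\Pi$, the frames of the rank two zip differ by diagonal matrices. Hence $\gamma y$ lies in the same component of $\Ig$ as a diagonal translate of $y$.
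\end{proof}

\section{Weights of automorphic forms}

In this section we prove Theorem \ref{thm intro}. We first determine which constant sections on $\Ig$ are regular along the boundary, and then extract such sections from an automorphic form.

\subsection{Admissible vectors}
Let $\alpha_{\eta,i}$ be the $i$-th simple root of the factor of $\mathsf{G}$ indexed by $\eta$. Let $i$ be a break of $\p$, and let $\eta\in\Theta_\p$ with $a_\eta\neq i$. Then $\alpha_{\eta,i}$ is a root of $L$. If $\theta$ is the first index after $\eta$ with $a_\theta=i$, we put
\[c(\eta,i)=(p_\eta\cdots p_{\theta-1})^{-1}.\]
Choose $\delta\in X_*(T)\otimes\Q$ with $\langle\alpha_{\eta,i},\delta\rangle=c(\eta,i)$ for these roots, and $\langle\alpha,\delta\rangle=0$ for all other simple roots. It defines a grading $V=\bigoplus_mV_m$ on each representation $V$ of $L$. The group $\Gamma\subset L(k)$ preserves this grading, since it is block diagonal. In case (C) we take $\delta=0$.

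Fix a leg $\theta\in\Theta_\p$, and let $i=a_\theta$. The legs in $\Theta_\p$ of the rank two zip on $\langle e_i,e_{i+1}\rangle$ are the $\eta$ with $a_\eta=i$. From now on the symbols $\eta^\pm$, $q_\eta$, $D'_\eta$ and $h_\eta$ refer to this rank two datum. Define numbers $b_\eta$ for $\eta\in\Theta_\p$ by
\[b_\theta=1,\qquad b_{\eta+1}=p_\eta b_\eta\quad\text{for}\ \eta\neq\theta^-,\]
and put
\[\tau_\theta=\sum_{\eta\in\Theta_\p}b_\eta\,\alpha_{\eta,i}^\vee,\qquad u_\theta(z)=\prod_{\theta^-<\eta<\theta}x_{\eta,i}\big(z^{c(\eta,i)}\big).\]
Here $z$ lies in a perfect ring, and $x_{\eta,i}(z)$ is the root element $e_{i+1}\mapsto e_{i+1}+ze_i$. In case (C) the product is empty. On a representation $V$ of $L$ we have a finite expansion $u_\theta(z)=\sum_{r\geq 0}z^ru_{\theta,r}$ with $r\in\Z[1/p]$. By the choice of $\delta$,
\begin{equation}\label{eq degree}
u_{\theta,r}(V_m)\subset V_{m+r}.
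\end{equation}
It is essential that one grading satisfies this for all legs at once.

\begin{definition}
A homogeneous vector $w\in V$ is admissible if, for every leg $\theta$, the component of weight $\nu\in X^*(T)$ of $u_{\theta,r}w$ is zero whenever $\langle\nu,\tau_\theta\rangle<(q+1)r$.
\end{definition}

A product of admissible vectors in $\bigoplus_NV(N\lambda)$ is admissible, because $u_\theta(z)$ and $T$ act by ring automorphisms.

Let $R\supset k$ be a rank one valuation ring, with algebraically closed fraction field $K$ and valuation $v$. Consider a zip over $R$ which is the direct sum of a rank two zip, of the type of $\langle e_i,e_{i+1}\rangle$, and of the complementary summand of $\mathbf{z}_0$. Give it a frame over $K$ which respects the sum and is constant on the second summand. We call this a \emph{test zip at $\theta$} if $v(h_\theta)=q-1$ and all other partial Hasse invariants of the rank two summand are units. Its special fiber is $\mathbf{z}_\theta$. Such zips exist: starting from $\mathbf{z}_\theta$, move the line $C_\theta$ away from $D'_\theta$. For a representation $V$ of $L$, the frame identifies the sections over $R$ of the associated bundle with a lattice $\V_R\subset V\otimes K$.

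\begin{lemma}\label{lem local}
For a test zip at $\theta$, there are $z_0\in K$ and $t\in T(K)$ such that
\[v(z_0)=-(q+1),\qquad v(\nu(t))=-\langle\nu,\tau_\theta\rangle\quad\text{for all}\ \nu\in X^*(T),\]
and $\V_R=u_\theta(z)\,t\,(V\otimes R)$ for all $z\in z_0+R$. In particular, admissible vectors lie in $\V_R$.
\end{lemma}
\begin{proof}
The frame is integral at the primes other than $\p$, and on the constant summand. So we only consider the rank two summand at $\p$. The valuations $d_\eta$ of $e_i\wedge e_{i+1}$ in $\det M_\eta$ satisfy $d_{\eta+1}=p_\eta d_\eta$, hence they vanish. Thus for each leg $\eta$ of this summand there is $t_\eta\in K^\times$ such that $t_\eta^{-1}e_i$ generates $C_\eta$ and $t_\eta e_{i+1}$ generates $M_\eta/C_\eta$. By \eqref{eq Dprime},
\[v(h_\eta)=q_\eta v(t_{\eta^-})-v(t_\eta).\]
The unique solution of these equations is $v(t_\eta)=b_\eta$. Note that $q_\theta b_{\theta^-}=q$.

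For a leg $\eta\neq\theta$ we have $M_\eta=C_\eta\oplus D'_\eta$, with basis $(t_\eta^{-1}e_i,\,t_\eta e_{i+1})$. At $\theta$, choose $z_0$ so that
\[\big(t_\theta^{-1}e_i,\ t_\theta(e_{i+1}+ze_i)\big)\]
is a basis of $M_\theta$ for $z=z_0$. As $v(t_\theta)>0$, it is a basis for all $z\in z_0+R$. By \eqref{eq Dprime}, the line $D'_\theta$ is generated by $t_{\theta^-}^{q_\theta}e_{i+1}$. It equals $C_\theta$ in the special fiber, so the first coordinate $-z_0t_\theta t_{\theta^-}^{q_\theta}$ of this generator is a unit. Hence $v(z_0)=-(q+1)$.

If $a_\eta\neq i$, we transport the basis from the next leg back to $M_\eta$, which raises its coordinates to the power $c(\eta,i)$. The bases so obtained are the image of the standard ones under $u_\theta(z)t$, with $t$ as stated.

Finally, for $w\in V$ the weight $\nu$ component of $t^{-1}u_\theta(-z_0)w$ is $\sum_r\nu(t)^{-1}(-z_0)^r(u_{\theta,r}w)_\nu$. The $r$-th coefficient has valuation $\langle\nu,\tau_\theta\rangle-(q+1)r$. This gives the last assertion.
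\end{proof}

\subsection{The top component of an automorphic form}
Let $s\in H^0(X,\V(\lambda))$ be non-zero, and put $V=V(\lambda)$. As $X^\circ$ is dense, $s$ gives a non-zero $\Gamma$-equivariant function $\Ig\to V$. Write it as a sum of functions $s_{m'}$ with values in $V_{m'}$, and let $m$ be the largest degree with $s_m\neq 0$.

\begin{proposition}\label{prop top}
Every value of $s_m$ is admissible.
\end{proposition}
\begin{proof}
Fix a leg $\theta$, a weight $\nu$ and $r\geq 0$ with $\epsilon:=(q+1)r-\langle\nu,\tau_\theta\rangle>0$. Let $\xi$ be a linear form on $V$ which factors through the projection to the weight $\nu$. We must show that $\xi(u_{\theta,r}s_m)=0$. By \eqref{eq degree} we may assume $\langle\nu,\delta\rangle=m+r$. By Proposition \ref{prop dense}, it suffices to prove the vanishing at a split point $y$.

Put $i=a_\theta$. Let $S$ be $S_{i,i+1}$ in case (A) and $S_g$ in case (C). Let $S'$ be the component through $y$ of the scheme of frames over the perfection of $S^\circ$. Keeping the frames of the other factors constant, we get a map $S'\to\Ig$. Consider
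\[P(z)=\xi\big(u_\theta(z)s\big)=\sum_{r'\geq 0}z^{r'}\,\xi\big(u_{\theta,r'}\,s_{m+r-r'}\big),\]
with its coefficients restricted to $S'$. The terms with $r'<r$ vanish, by the maximality of $m$. So $P(z)=z^rP_1(z)$, where $P_1$ is a polynomial in some $z^{1/p^a}$ with constant term $\xi(u_{\theta,r}s_m)$. Suppose $P_1\neq 0$, and let $\psi\neq 0$ be its leading coefficient.

Let $v$ be a valuation on an algebraic closure $K$ of the function field of $S'$, lying over a component of $Z_\theta$. By Lemma \ref{lem Z} (1), after rescaling $v$ we get a test zip at $\theta$ over its valuation ring $R$. Since $s$ is regular on $X$, we have $s\in\V_R$. By Lemma \ref{lem local}, every $z\in-z_0+R$ satisfies
\[v(P(z))\geq-\langle\nu,\tau_\theta\rangle\quad\text{and}\quad v(z)=-(q+1),\qquad\text{hence}\qquad v(P_1(z))\geq\epsilon.\]
As $z$ runs through $-z_0+R$, its root $z^{1/p^a}$ also runs through a coset of $R$. The residue field is infinite, so all coefficients of $P_1$, expanded around a point of this coset, have valuation at least $\epsilon$. The leading coefficient is still $\psi$. Thus $v(\psi)>0$ for all such $v$, contradicting Proposition \ref{prop vanish}. Therefore $P_1=0$.
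\end{proof}

\subsection{The cone conjecture}

\begin{theorem}\label{thm main}
In cases {\rm (A)} and {\rm (C)}, the following conditions on $\lambda\in X^*(T)$ are equivalent.
\begin{enumerate}
\item $\lambda\in\Cone(X)$.
\item For some $N\geq 1$, the space $V(N\lambda)$ contains a non-zero $\Gamma$-invariant admissible vector.
\item $\lambda\in\Cone(\Zip)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (1). Replacing $\lambda$ by a multiple, we may choose $s$ as above. Let $w$ be a non-zero value of $s_m$. For $\gamma\in\Gamma$, the vector $\gamma w$ is also a value of $s_m$, so it is admissible by Proposition \ref{prop top}. The product
\[\prod_{\gamma\in\Gamma}\gamma w\ \in\ V(|\Gamma|\lambda)\]
is non-zero, invariant and admissible. This proves (2).

Assume (2), and let $w$ be such a vector. The identity component of $\Aut(\mathbf{z}_0)$ is killed by a power of Frobenius. So after replacing $w$ by a $p$-power and enlarging $N$ accordingly, $w$ is fixed by the group scheme $\Aut(\mathbf{z}_0)$. It then defines a non-zero section of $\V(N\lambda)$ on $\Zip^\circ$. Suppose that this section has a pole along the closure of some $\mathbf{z}_\theta$. On $\mathsf{G}$ the divisor has a dense $\mathsf{E}$-orbit, and by equivariance the leading coefficient of the pole vanishes nowhere on that orbit. The pullback of the section to a test zip at $\theta$ is then not integral, contradicting Lemma \ref{lem local}. By Lemma \ref{lem stack} the section is regular in codimension one, so it extends to the smooth stack $\Zip$. This proves (3).

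Finally, a non-zero section on $\Zip$ does not vanish at $\mathbf{z}_0$. As $X^\circ\neq\emptyset$, its pullback to $X$ is non-zero. So (3) implies (1).
\end{proof}

Since $X^\circ$ meets every connected component, the proof shows that each component of $X$ has the same cone, and that this cone does not depend on $K^p$.

\subsection{Example: the Hilbert-Siegel case}
In case (C), write a weight as $\nu=(\nu_{\theta,i})$ with $1\leq i\leq g$, the standard representation of the factor $\theta$ of $L$ corresponding to $C_\theta$. For $(k_\eta)\in\Z^\Theta$ and $\theta\in\Theta_\p$, put
\[\ell_\theta\big((k_\eta)\big)=\sum_{r=0}^{ef-1}p_\theta\,p_{\theta+1}\cdots p_{\theta+r-1}\,k_{\theta+r}.\]

\begin{corollary}\label{cor HS}
In case {\rm (C)}, the values on $\Ig$ of any section of $\V(\lambda)$ on $X$ involve only weights $\nu$ with
\begin{equation}\label{eq ineq}
\ell_\theta\big((\nu_{\eta,i})_\eta\big)\geq 0\qquad\text{for all}\ \theta\in\Theta\ \text{and}\ 1\leq i\leq g.
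\end{equation}
We have $\lambda\in\Cone(X)$ if and only if some $V(N\lambda)$ with $N\geq 1$ contains a non-zero vector fixed by $\prod_\p\GL_g(\F_\p)$, all of whose weights satisfy \eqref{eq ineq}. In particular, some positive power of $\bigotimes(\det C_\eta)^{k_\eta}$ has a non-zero section if and only if $\ell_\theta((k_\eta))\geq 0$ for all $\theta$.
\end{corollary}
\begin{proof}
Here $\delta=0$, $u_\theta=1$ and $\langle\nu,\tau_\theta\rangle=\ell_\theta((\nu_{\eta,g})_\eta)$. So admissibility is the condition \eqref{eq ineq} for $i=g$. Since $\Gamma$ contains the permutation matrices, a $\Gamma$-stable set of admissible vectors satisfies it for every $i$. Now apply Proposition \ref{prop top} and Theorem \ref{thm main}.
\end{proof}

For $g=1$ these inequalities define the cone spanned by the weights of the partial Hasse invariants, and we recover the description of $\Cone(X)$ in \cite{DK23}.

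\end{document}
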